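# Asynchronous Byzantine Agreement with Near-Linear Communication in the Full-Information Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Large distributed systems must reach agreement without having every pair of participants exchange messages. Known protocols that avoid this quadratic cost rely on synchronized rounds, private channels, or cryptography with a trusted setup. We show that none of these is needed against a static adversary. Our protocol runs on an asynchronous network of $n$ parties and tolerates $(1/3-\epsilon)n$ Byzantine faults, even when the adversary is computationally unbounded and sees every message and internal state. With high probability, all honest parties agree in polylogarithmic time after sending $\widetilde O(n)$ bits in total. A variant limits every party to $\widetilde O(\sqrt n)$ bits. The main step is an asynchronous protocol for almost-everywhere agreement in which each party sends only polylogarithmically many bits.

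## 1 Introduction

In Byzantine agreement, $n$ parties must agree on the input bit of an honest party, although some parties behave arbitrarily (Pease et al., 1980). A central question is how much communication this requires. With a linear number of faults, error-free protocols need $\Omega(n^2)$ messages (Dolev and Reischuk, 1985). Randomized protocols that allow a small error can do better.

The existing improvements all restrict the adversary in one of two ways. Either it must deliver messages within known deadlines, or it cannot learn some secret held by the honest parties. The *asynchronous full-information model* makes neither assumption. Kapron et al. (2010) showed that agreement against a static adversary can be fast in this model, but their protocol uses all-to-all communication. To our knowledge, it has remained open whether $o(n^2)$ bits suffice for any constant fraction of faults.

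In this paper, we show that $\widetilde O(n)$ bits and polylogarithmic time suffice, with error $n^{-c}$ for any constant $c$ and up to $(1/3-\epsilon)n$ faults (Theorem 3). The communication is linear up to a polylogarithmic factor. The constant $1/3$ cannot be increased (Bracha and Toueg, 1985).

We first show how a small committee can agree on a value that is both unpredictable and much shorter than the committee's size. Shortness is what prevents the scheduler from steering an election. We then connect such elections into a tournament, with a local waiting rule that makes almost all of them take place in the intended order. Finally, we spread the outcome to every honest party by polling.

Section 2 illustrates the obstacles created by asynchrony. Section 3 presents the model, the protocol, and the results. Section 4 discusses limitations. All proofs are in the appendix.

**Related Literature.** In the synchronous full-information model, King et al. (2006) introduced a tournament of local elections that gives agreement among almost all parties at polylogarithmic cost per party. King and Saia (2009) and King et al. (2011) extended the agreement to all parties with $\widetilde O(n^{3/2})$ bits, and Braud-Santoni et al. (2013) reduced this to $\widetilde O(n)$. The extension step of the last paper tolerates asynchrony, but it starts from the synchronous tournament. We follow this two-stage plan. Our second stage adapts the quorums and poll lists of these papers, together with the rule of Braud-Santoni et al. that an overloaded party resumes answering after it has decided.

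Subquadratic asynchronous protocols use secrets. Dani et al. (2014) form quorums with $\widetilde O(\sqrt n)$ bits per party, assuming private channels and $(1/4-\epsilon)n$ static faults. Our balanced variant reaches agreement at the same cost, without private channels and with more faults. Cohen et al. (2020) and Blum et al. (2020) handle adaptive corruptions using cryptography and a trusted setup. Mizrahi and Wattenhofer (2026) obtain subcubic coin tossing against adaptive corruptions over private channels.

Without secrets, the protocol of Kapron et al. (2010) takes polylogarithmic time for error $1/\mathrm{polylog}(n)$ and quasi-polynomial time for error $1/\mathrm{poly}(n)$. Huang et al. (2024) give a polynomial-time protocol with optimal resilience, even against adaptive corruptions. We run their protocol inside committees of polylogarithmic size.

Our election starts from the lightest-bin rule of Feige (1999), which Kapron et al. were the first to adapt to asynchrony. Its compression step uses random clauses of logarithmic width, in the spirit of Kahn and Kalai (2013). Converting an unpredictable value into a representative subset follows Russell and Zuckerman (2001), and the closure argument on expanders follows Upfal (1994).

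## 2 Motivating Example: The Lightest Bin under Delays

Suppose that $m$ processes, of which 30% are faulty, wish to elect half of their number. Each picks one of two bins at random, and the less popular bin wins. In a synchronous network, each bin contains about $0.35m$ honest processes, so the winners are representative.

In an asynchronous network, a process cannot wait for more than $0.7m$ choices, because the faulty processes may be silent. The adversary can therefore hold back $0.3m$ honest choices after seeing them. Table 1 shows the result.

| | Honest, heard | Honest, delayed | Faulty | Apparent size |
|---|---|---|---|---|
| Bin 1 | $0.05m$ | $0.30m$ | $0.29m$ | $0.34m$ |
| Bin 2 | $0.35m$ | $0$ | $0.01m$ | $0.36m$ |

*Table 1: Bin 1 wins, and about 85% of its apparent members are faulty.*

Two further difficulties arise when elections are combined. First, the adversary can delay an early election until the later ones have finished. It then knows which winning position matters and needs to capture only that one. Second, if a party checks the outcome by polling, the adversary can observe the poll early and arrange for the polled parties to be misinformed. Our protocol addresses all three problems.

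## 3 The Proposed Protocol

We begin with the model and the agreement protocol used inside committees. We then describe the election primitive, the tournament, and the extension to all parties.

### 3.1 Setup

There are $n\ge2$ parties with known identities $[n]=\{1,\dots,n\}$. Each has an input bit and can toss coins. Fix $\epsilon\in(0,1/3)$ and an error probability $\eta\in(0,1/2]$.

**Assumption 1 (Asynchronous authenticated channels).** *Every pair of parties has a channel that identifies the sender. The adversary schedules all deliveries, but it must eventually deliver each message between honest parties.*

**Assumption 2 (Static full-information adversary).** *Knowing the protocol, the adversary chooses the inputs and at most $(1/3-\epsilon)n$ faulty parties before the execution. It controls these parties, has unlimited computing power, and sees all messages, states, and past coin tosses.*

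We count all bits sent by honest parties, including those sent after they output. To measure time, we let all honest parties start by time zero and take the longest delay of an honest message as one unit. Parties have no clocks, and local computation is free.

Write $\Lambda=\epsilon^{-1}\log_2(n/\eta)$. Throughout, $\mathrm{poly}(\cdot)$ denotes a polynomial with absolute constants. The protocol uses fixed tables that depend only on $n,\epsilon,\eta$. Each party can find them by exhaustive search, and the adversary knows them in advance, so they require no setup.

**Definition 1 (Stall).** *A protocol stalls if it reaches a state in which all honest processes have started, all messages between them have been processed, and some honest process has no output.*

Suppose that honest processes send at most $X$ messages and no stall occurs. Then all of them output within $X+1$ time units after the last one starts, because until then a new message is processed in every unit.

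**Proposition 1 (Huang et al., 2024).** *For all $m,q\ge1$, there is a binary agreement protocol for $m$ processes with the following properties whenever fewer than $m/3$ are faulty. Each honest process sends $\mathrm{poly}(m,q)$ bits. Honest outputs always agree and equal the input of an honest process that has started. The probability of a stall is at most $2^{-q}$.*

This is a truncated form of their protocol. That protocol repeats the loop of Bracha (1987), which never violates agreement or validity, and uses polynomially many reliable broadcasts per iteration. They show that a block of $\mathrm{poly}(m)$ iterations, begun with fresh weights, leads to a decision with high probability. We run $O(q)$ blocks and discard messages that belong to none of their broadcasts. A stall counts as a failure to decide, since the faulty processes can fall silent at that point.

### 3.2 Sampling under adversarial scheduling

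The scheduler of an $m$-member committee has $2^{\Theta(m)}$ ways to choose who is heard. The following protocol, called Sample, limits the effect of this freedom to $2^{o(m)}$ outcomes, none of which the adversary can make likely.

1. Each process draws one of four symbols uniformly at random.
2. The processes agree on a set $S$ of at least $2m/3$ processes and on their symbols.
3. They find the first symbol that is least frequent in $S$. Let $W$ consist of the members of $S$ with this symbol and *all processes outside $S$*.
4. They output $\Phi(W)$, where $\Phi$ is the compression map of Lemma 1 in the appendix.

Delays cannot remove an honest process from $W$, and $W$ contains at most half of the processes. The map $\Phi$ shortens the description of $W$ while retaining some of the honest randomness in it.

**Theorem 1 (Short unpredictable values).** *For all sufficiently large $m$, Sample has outputs in a set $\mathcal Y$ with $\ln|\mathcal Y|\le m^{0.95}$. If a fixed set of fewer than $m/3$ processes is faulty, then:*

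*(a) each honest process sends $\mathrm{poly}(m)$ bits, and honest outputs always agree;*

*(b) the probability of a stall is at most $2^{-m}$;*

*(c) for each $y\in\mathcal Y$, the probability that some honest process outputs $y$ is at most $4\exp(-m^{0.4})$.*

The proof is in Appendix S1.1.

### 3.3 Almost-everywhere agreement

Set $L=\lceil\log_2n\rceil$ and $\delta=\epsilon/(100L)$. The tournament has levels $j=0,\dots,L$, and the *nodes* at level $j$ form the group $G_j=\mathbb F_2^{L-j}$. Deleting the last bit of a node $a$ gives its parent $\bar a$. The children of $u$ are $u0$ and $u1$.

Lemma 2 provides $D=\mathrm{poly}(\Lambda)$ generators $s_1,\dots,s_D\in\mathbb F_2^L$, including $s_1=0$ and the unit vectors. At level $j$, we truncate them to $L-j$ bits and call $u$ and $u+s_d$ *adjacent*. The resulting graph is an expander, and each node is adjacent to itself. For a large absolute constant $C_0$, let

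$$
k=\left\lceil (C_0D\Lambda/\delta^2)^{20}\right\rceil,\qquad m=2kD .
$$

Then $m=\mathrm{poly}(\Lambda)$ and

$$
m^{0.95}\le\delta^2k,\qquad m\ge(C_0\Lambda)^{20}. \tag{1}
$$

Every node has $2k$ *slots*, indexed by $\{0,1\}\times[k]$. Slots are held by virtual processes called *agents*. There is one agent for each level-0 slot, and a public rule distributes the agents among the parties as evenly as possible.

Every node $u$ also has a *committee* with $m$ *seats*. For $d\in[D]$ and a slot index $x$, seat $(d,x)$ is run by the agent holding slot $x$ of node $u+s_d$. Thus an agent holding a slot of $a$ runs $D$ seats. The one with $d=1$ belongs to committee $a$ and is the agent's *home seat*.

Each seat has an address book with one write-once entry for every seat of every adjacent committee. At level 0, all entries are known. A message specifies its source seat, target seat, and purpose. It is sent once the source's entry for the target is filled. It is processed once the target's entry for the source is filled and names the actual sender. Messages that cannot yet be used are stored.

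The tournament consists of the following rules.

1. **Wait.** A level-0 seat starts immediately. A higher seat in committee $u$ has $2D$ flags, one for each $(d,c)\in[D]\times\{0,1\}$. The flag records that the child $(u+s_d)c$ has finished. The seat starts when at least a fraction $1-2\delta$ of its flags are set.

2. **Elect.** On starting, a seat runs Sample with its committee, stopping if it would exceed the bit bound in Theorem 1. An output $y$ designates slot $(\sigma_i(y),i)$ of the committee's node as its $i$th winner, where $\sigma:\mathcal Y\to\{0,1\}^k$ is the table of Lemma 3. If an agent's home seat in committee $uc$ finds that the agent's slot is the $i$th winner, the agent takes slot $(c,i)$ of node $u$. It also keeps running its earlier seats.

3. **Announce.** Below level $L$, a seat that has an output announces "finished." For each $i\in[k]$, it also announces the name of the $i$th winner, once its entry for that slot's home seat is filled. For every walk $b=v_0,v_1,\dots,v_4=a$ of adjacent nodes, each of these $k+1$ items travels from committee $b$ to committee $a$ along the $D$ routes
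$$
b\to v_0+s_d\to v_1+s_d\to\cdots\to v_4+s_d\to a,\qquad d\in[D].
$$
At each hop, a seat takes the first value received from more than half of the preceding committee and forwards it once to all seats of the next. A seat of $a$ *accepts* a value over the walk if the value arrives in this way on more than half of the routes.

4. **Fill the address book.** Consider a seat of committee $u$ whose agent advanced from node $a$. Suppose $u'$ is adjacent to $u$, $u''$ is adjacent to $u'$, and $b=u''c$. Fix a walk of length four from $b$ to $a$ whose nodes all have parents in $\{u'',u',u,\bar a\}$. To obtain one, apply to $a$ the three generators leading from $\bar a$ to $u''$, adjust the last bit, and reverse the walk. The entry for a seat of $u'$ belonging to slot $(c,i)$ of $u''$ is the $i$th name that the agent's previous home seat accepts over this walk. Flags are set from the item "finished" in the same way, with $u'=u$.

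5. **Descend.** When they start, the seats at level $L$ also run Proposition 1, with $q=m$ and the corresponding bit limit, on the inputs of their host parties. Their *result* is $(v,y)$, where $v$ is the agreed bit and $y$ is the output of Sample. When an agent's level-$(j+1)$ home seat has a result, each of the agent's level-$j$ seats sends it to its own committee. A level-$j$ seat takes as its result the first value received from more than $m/3$ seats.

6. **Take repeated majorities.** A level-0 seat calls its result its round-0 value. For $r=0,\dots,L-1$, it sends its round-$r$ value to all seats of adjacent committees. A seat in committee $u$ takes as its round-$(r+1)$ value the first value reported for round $r$ by more than half of the $Dm$ pairs consisting of an index $d$ and a seat of $u+s_d$. It does not wait for its own earlier values. A party *adopts* a pair when more than half of its agents have that pair as the round-$L$ value of their level-0 home seats.

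Rule 1 protects the order of the elections. Rule 6 confines misinformation to a set determined by the faulty parties alone, which makes later polling safe.

**Theorem 2 (Almost-everywhere agreement).** *Under Assumptions 1 and 2, each honest party sends $\mathrm{poly}(\Lambda)$ bits in every execution of the tournament. There is a set $I$, depending only on the set of faulty parties, that consists of all but at most $\delta n$ of the honest parties and has the following property.*

*Fix any $Z\subseteq\mathcal Y$ with $|Z|\le n$ before the execution. With probability at least $1-\eta/2$, all members of $I$ adopt the same pair $(v,y)$ within time $\mathrm{poly}(\Lambda)$, the bit $v$ is the input of an honest party, and $y\notin Z$.*

The proof is in Appendix S1.2.

### 3.4 Agreement among all parties

A party does not know whether it belongs to $I$, so it checks the outcome by polling. To prevent flooding, a request is answered only if it is endorsed by a quorum determined by $y$.

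We give two variants. The *light* variant uses polls of size $\ell=m$, and the *balanced* variant uses $\ell=m\lceil\sqrt n\rceil$. If $m\lceil\sqrt n\rceil>n$, then $n\le4m^2$, and we simply run Proposition 1 on all parties with $q=m$. Otherwise, set $A=2^{24}\ell$ and $R=\lceil4n/\eta\rceil$. Lemma 4 provides *quorums* $Q(y,i)\subseteq[n]$ of size $m$ and *poll lists* $P(i,r)\subseteq[n]$ of size $\ell$, for $y\in\mathcal Y$, $i\in[n]$, and $r\in[R]$.

Each party $i$ draws a uniform label $r_i\in[R]$ and follows these rules alongside the tournament.

1. **Collect candidates.** In the light variant, a party that has adopted $(v,y)$ sends $y$ to each $i$ whose quorum $Q(y,i)$ contains it. Party $i$ treats $y'$ as a candidate if more than half of $Q(y',i)$ sends it $y'$. In the balanced variant, a party that has adopted $(v,y)$ sends $y$ to a uniformly random set of $\ell$ parties. Party $i$ treats the first value from each member of $P(i,r_i)$ as a candidate.

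2. **Request.** For each candidate $y'$, party $i$ sends $r_i$ to $Q(y',i)$.

3. **Endorse.** A party that has adopted $(v,y)$ and belongs to $Q(y,i)$ takes the first label $r$ received from $i$ and sends $(i,r)$ to $P(i,r)$.

4. **Answer.** A member of $P(i,r)$ that has adopted $(v,y)$ admits the request $(i,r)$ once more than half of $Q(y,i)$ has sent it. A party answers its first $A$ admitted requests by sending its adopted pair to the requester. In the light variant only, it answers all further admitted requests once it has itself decided on that pair.

5. **Decide.** Party $i$ decides on the first pair received from more than half of $P(i,r_i)$ and outputs its bit.

**Theorem 3 (Near-linear asynchronous agreement).** *Under Assumptions 1 and 2, each variant satisfies the following with probability at least $1-\eta$. Within time $\mathrm{poly}(\Lambda)$, all honest parties output the same bit, which is the input of an honest party. Moreover:*

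*(a) in the light variant, honest parties send $n\cdot\mathrm{poly}(\Lambda)$ bits in total;*

*(b) in the balanced variant, each honest party sends $\sqrt n\cdot\mathrm{poly}(\Lambda)$ bits.*

The proof is in Appendix S1.3. For constant $\epsilon$ and $\eta=n^{-c}$, these are the bounds stated in the introduction.

## 4 Conclusion

We have shown that near-linear communication for Byzantine agreement against a static adversary requires neither synchrony nor secrecy. Our bounds match the synchronous bounds of Braud-Santoni et al. (2013) and King et al. (2011) up to polylogarithmic factors. The dependence on $1/\epsilon$ and $\log(1/\eta)$ is polynomial.

The result concerns communication and time only. The polylogarithmic exponents are large, and the tables are obtained by the probabilistic method and have quasi-polynomial size. Explicit tables would be needed for a practical protocol. We also leave open whether one protocol can satisfy both bounds of Theorem 3, and whether subquadratic communication is possible in this model with $\lfloor(n-1)/3\rfloor$ faults.

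## References

Alon, N. and Roichman, Y. (1994). Random Cayley graphs and expanders. *Random Structures & Algorithms* 5.

Ben-Or, M., Kelmer, B., and Rabin, T. (1994). Asynchronous secure computations with optimal resilience. *PODC*.

Blum, E., Katz, J., Liu-Zhang, C.-D., and Loss, J. (2020). Asynchronous Byzantine agreement with subquadratic communication. *TCC*.

Bracha, G. (1987). Asynchronous Byzantine agreement protocols. *Information and Computation* 75.

Bracha, G. and Toueg, S. (1985). Asynchronous consensus and broadcast protocols. *Journal of the ACM* 32.

Braud-Santoni, N., Guerraoui, R., and Huc, F. (2013). Fast Byzantine agreement. *PODC*.

Cohen, S., Keidar, I., and Spiegelman, A. (2020). Not a COINcidence: Sub-quadratic asynchronous Byzantine agreement WHP. *DISC*. arXiv:2002.06545.

Dani, V., King, V., Movahedi, M., and Saia, J. (2014). Quorums quicken queries: Efficient asynchronous secure multiparty computation. *ICDCN*. arXiv:1310.3486.

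Dolev, D. and Reischuk, R. (1985). Bounds on information exchange for Byzantine agreement. *Journal of the ACM* 32.

Feige, U. (1999). Noncryptographic selection protocols. *FOCS*.

Huang, S.-E., Pettie, S., and Zhu, L. (2024). Byzantine agreement with optimal resilience via statistical fraud detection. *Journal of the ACM* 71. arXiv:2206.15335.

Kahn, J. and Kalai, G. (2013). Functions without influential coalitions. Preprint.

Kapron, B. M., Kempe, D., King, V., Saia, J., and Sanwalani, V. (2010). Fast asynchronous Byzantine agreement and leader election with full information. *ACM Transactions on Algorithms* 6.

King, V., Lonargan, S., Saia, J., and Trehan, A. (2011). Load balanced scalable Byzantine agreement through quorum building, with full information. *ICDCN*.

King, V. and Saia, J. (2009). From almost everywhere to everywhere: Byzantine agreement with $\widetilde O(n^{3/2})$ bits. *DISC*.

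King, V., Saia, J., Sanwalani, V., and Vee, E. (2006). Scalable leader election. *SODA*.

Mizrahi, M. and Wattenhofer, R. (2026). Subcubic coin tossing in asynchrony without PKI. arXiv:2603.02071.

Pease, M., Shostak, R., and Lamport, L. (1980). Reaching agreement in the presence of faults. *Journal of the ACM* 27.

Russell, A. and Zuckerman, D. (2001). Perfect information leader election in $\log^*n+O(1)$ rounds. *Journal of Computer and System Sciences* 63.

Upfal, E. (1994). Tolerating a linear number of faults in networks of bounded degree. *Information and Computation* 115.

# Appendix

## S1 Theoretical Proofs

### S1.1 Proof of Theorem 1

Let $f=\lceil m/3\rceil-1$. We implement Step 2 of Sample by the common-subset protocol of Ben-Or et al. (1994).

Each process sends its symbol by the reliable broadcast of Bracha (1987), and malformed symbols are ignored. Honest processes never obtain different symbols from one sender. They all eventually obtain the true symbol of an honest sender, and a symbol obtained by one honest process is eventually obtained by all.

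For each $i\in[m]$, the processes run an instance of Proposition 1 with $q=3m$. A process enters instance $i$ with input 1 when it obtains the symbol of $i$, unless it has already entered. Once it sees $m-f$ instances output 1, it enters all remaining instances with input 0. When all instances have finished, it lets $S$ be the set of those with output 1 and waits for their symbols. Part (a) follows, and $|S|\ge m-f\ge2m/3$.

For (b), note that the inputs of an instance may depend on the execution. Guessing them in advance loses a factor of at most $2^m$, so some instance stalls with probability at most $m2^m2^{-3m}\le2^{-m}$. Suppose none stalls. Consider a state in which all honest processes have started Sample and no message between them is in transit.

If no honest process has entered any instance with 0, every instance of an honest sender has output 1. Otherwise, some honest process has seen $m-f$ outputs equal to 1. Each of those instances had an honest input 1, so every honest process has obtained its symbol, entered it, and output 1. In both cases, all honest processes have seen $m-f$ ones. They have therefore entered and finished every instance and obtained the symbols of $S$. Hence Sample has not stalled.

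For (c), let $H$ be the set of honest processes and let $H_z$ be those whose symbol is $z$. We may regard the symbols as drawn in advance and revealed when the processes start. The complement of $W$ has at least $\frac34|S|\ge m/2$ elements. If $z$ is the selected symbol, then $W\supseteq H_z$. Lemma 1 and a union bound over the four symbols give (c), along with the bound on $|\mathcal Y|$. $\square$

### S1.2 Proof of Theorem 2

Each party hosts at most $4k$ agents, and each agent runs at most $(L+1)D$ seats. By translation symmetry, a committee occupies at most $7D^5$ positions on routes. Every seat therefore sends $\mathrm{poly}(\Lambda)$ bits, whatever it receives. This proves the communication bound.

For a function $g$ on $G_j$, write $\mathbb Eg$ for its uniform average and

$$
Tg(u)=\frac1D\sum_{d=1}^Dg(u+s_d).
$$

The *density* of $X\subseteq G_j$ is $\mathbb E\mathbf 1_X$. For $u\in G_{j+1}$, let $\bar{\mathbf 1}_X(u)$ be the fraction of the two children of $u$ that lie in $X$. We view an execution as a sequence of actions by individual seats and parties.

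#### S1.2.1 Good slots and committees

We define *good slots*, each with an honest agent as its *owner*, and sets of committees $C_j\subseteq G_j$. A seat is *good* if it belongs to a good slot, and we then always mean the copy run by the owner. Let $h_j(a)$ be the fraction of good slots of $a$ and let $\rho_j=\mathbb Eh_j$. The fraction of good seats in committee $u$ is $Th_j(u)$.

At level 0, the good slots are those of honest agents. Let $C_0=\{u:Th_0(u)>2/3\}$, where from now on $C_0$ denotes this set, and let $\tau_{-1}$ be the beginning of the execution.

Given the objects at level $j<L$, define

$$
\begin{aligned}
V_{j+1}&=\{u\in G_{j+1}:T\mathbf 1_{C_j}(b)\ge11/12\text{ for both children }b\text{ of }u\},\\
E_j&=\{b\in C_j:\bar b\in V_{j+1}\}.
\end{aligned}
$$

A committee $b\in C_j$ has *finished* once one of its good seats has an output from Sample. Call the first such output $y_b$. Let $\tau_j$ be the first action after which the finished members of $E_j$ have density at least $1-5\delta$ in $G_j$. Let $F_j$ be the set of these members, and let $F_j^-$ be those that finished strictly before $\tau_j$. If $\tau_j$ never occurs, the higher-level objects are undefined.

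Slot $(c,i)$ of $u\in G_{j+1}$ is good if $b=uc$ lies in $F_j$ and slot $(\sigma_i(y_b),i)$ of $b$ is good. It inherits that slot's owner. Finally, $C_{j+1}$ consists of the nodes $u\in V_{j+1}$ satisfying

$$
Th_{j+1}(u)>\tfrac23,\qquad
T\bar{\mathbf 1}_{E_j}(u)\ge1-2\delta,\qquad
T\bar{\mathbf 1}_{F_j^-}(u)<1-4\delta. \tag{S1}
$$

The good slots at level $j+1$ and the set $C_{j+1}$ are determined by the history through $\tau_j$.

#### S1.2.2 Properties of every execution

We show that the following hold at each level for which $C_j$ is defined.

**(i)** A good seat of a committee in $C_j$ never has an incorrect entry for a good seat of an adjacent committee in $C_j$.

**(ii)** No good seat of a committee in $C_j$ starts before $\tau_{j-1}$.

**(iii)** Every good seat of $b\in C_j$ that has an output from Sample has output $y_b$.

**(iv)** Suppose that $j<L$, that $a,b\in E_j$, and that all nodes of a walk of length four from $b$ to $a$ have parents in $V_{j+1}$. Any item accepted over this walk by a good seat of $a$ was previously announced by a good seat of $b$.

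Statements (i) and (ii) are immediate at level 0. At any level, (i) implies that the links between the good seats in question are authenticated. More than two thirds of the seats of each committee in $C_j$ are good, so Theorem 1(a) gives (iii).

For (iv), each of the five intermediate positions lies outside $C_j$ on at most $D/12$ routes. Hence at least $7D/12$ routes lie entirely in $C_j$. An accepted value must arrive on one of them. On such a route, every majority contains a good seat, so the value can be traced back to a good seat of $b$.

We next derive (i) at level $j+1$. Use the notation of Rule 4, with $u,u'\in C_{j+1}$. Since both seats are good, $a$ and $b$ belong to $F_j\subseteq E_j$. Thus $u'',u',u,\bar a$ all lie in $V_{j+1}$, and (iv) applies. The entry was therefore announced by a good seat of $b$. By (iii), that seat identified the correct winning slot. This slot is good, so by (i) at level $j$ the announced name is its owner's.

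For (ii) at level $j+1$, consider a good seat of $u\in C_{j+1}$. By (iv), its flag for a child in $E_j$ is set only after that child has finished. Before $\tau_j$, the fraction of its flags that are set is therefore at most

$$
\bigl(1-T\bar{\mathbf 1}_{E_j}(u)\bigr)+T\bar{\mathbf 1}_{F_j^-}(u)<1-2\delta .
$$

The seat cannot have started. This completes the induction.

#### S1.2.3 The probability of failure

Call an output of $b\in C_j$ *lossy* if the fraction of good slots among its $k$ winners is less than $h_j(b)-\delta$.

Condition on the history through $\tau_{j-1}$. This fixes $C_j$ and the good slots at level $j$. By (i) and (ii), the good seats of any $b\in C_j$ subsequently run Sample with fresh coins over authenticated links. An adversary controlling the other seats can simulate the rest of the system. Stalls and outputs occur in finite prefixes, and any finite prefix extends to a schedule that delivers all messages. Theorem 1 therefore applies even if some address-book entry is never filled.

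It follows that $b$ stalls with conditional probability at most $2^{-m}$. By Lemma 3, fewer than $2k$ outputs are lossy, so its output is lossy with conditional probability at most $8k\exp(-m^{0.4})$. In the same way, if the root belongs to $C_L$, its binary agreement stalls with probability at most $2^{-m}$. Its Sample output lies in $Z$ with probability at most $4n\exp(-m^{0.4})$.

There are fewer than $4n$ committees. By (1), the probability of any of these events is at most

$$
(4n+1)2^{-m}+(32kn+4n)\exp(-m^{0.4})\le\eta/2 .
$$

For the rest of the proof, assume that none occurs.

#### S1.2.4 Progress to the root

We prove by induction that $\tau_{j-1}$ occurs and

$$
\rho_j\ge\rho_0-6\delta j,\qquad \mathbb E\mathbf 1_{C_j}\ge1-5\delta^2. \tag{S2}
$$

We also prove that level $j$ is *ready* by time $j\cdot\mathrm{poly}(\Lambda)$. This means that all good seats of committees in $C_j$ have started and have filled all entries covered by (i).

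Let $N=2k2^L$ be the number of agents. Rounding in their distribution changes the honest fraction by at most $n/N\le1/(2k)$, so $\rho_0\ge2/3+0.9\epsilon$. The first inequality in (S2) thus implies

$$
\rho_j\ge2/3+84\delta. \tag{S3}
$$

Lemma 2(a) now gives the base case.

Assume the claims at level $j<L$. By Lemma 2(a), the nodes with $T\mathbf 1_{C_j}<11/12$ have density at most $\delta^2$. The complements of $V_{j+1}$ and $E_j$ consequently have densities at most $2\delta^2$ and $7\delta^2\le\delta$. Level $j$ is ready and no committee in $C_j$ stalls, so all their good seats output within a further $\mathrm{poly}(\Lambda)$ time. In particular, $\tau_j$ occurs.

The nodes outside $F_j$ have density at most $5\delta$, and no output in $F_j$ is lossy. Hence $\rho_{j+1}\ge\rho_j-6\delta$. We also have $\mathbb E\bar{\mathbf 1}_{E_j}\ge1-\delta$ and $\mathbb E\bar{\mathbf 1}_{F_j^-}<1-5\delta$. By (S3) and Lemma 2(a), each condition in (S1) fails on a set of density at most $\delta^2$. Adding the complement of $V_{j+1}$ gives (S2) at level $j+1$.

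Every owner of a good slot at level $j+1$ takes that slot when its level-$j$ home seat outputs. All good seats of each $b\in E_j$ announce "finished" and the correct names of the good winners. On any walk covered by (iv), these items traverse the routes contained in $C_j$ within six time units and are accepted. This fills every required entry. It also sets every flag for a child in $E_j$ at the good seats of committees in $C_{j+1}$. By (S1), these seats start, so level $j+1$ is ready.

The group $G_L$ has one node, so (S2) places the root in $C_L$. Its good seats obtain a common result $z=(v,y)$ within time $\mathrm{poly}(\Lambda)$. The bit $v$ is an honest input, and $y\notin Z$.

#### S1.2.5 The descent

We construct sets $B_j\subseteq C_j$ of density at least $1-\delta$ such that all good seats of committees in $B_j$ obtain the result $z$. Start with $B_L=G_L$.

Given $B_{j+1}$, let $K_j=\{b\in F_j:\bar b\in B_{j+1}\}$ and $g=h_j\mathbf 1_{K_j}$. For $b\in K_j$, let $g'(b)$ be the fraction of its $2k$ slots that are both good and winning. Set $g'=0$ elsewhere. Then

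$$
\mathbb Eg\ge\rho_j-6\delta,\qquad
\mathbb Eg'=\tfrac12\mathbb E\bigl[h_{j+1}\mathbf 1_{B_{j+1}}\bigr]\ge\tfrac12(\rho_{j+1}-\delta).
$$

Define

$$
B_j=\{u\in C_j:Tg(u)>2/3,\ Tg'(u)>1/3\}.
$$

By (S2), (S3), and Lemma 2(a), its complement has density at most $7\delta^2\le\delta$.

Consider the owner of a good slot of a node in $K_j$. If the slot loses, the owner does not advance and sends no result at level $j$. If it wins, the owner has a good home seat in a committee of $B_{j+1}$ and sends $z$. Thus a good seat of $u\in B_j$ receives $z$ from more than $m/3$ seats and any other value from fewer than $m/3$. Its result is $z$. Each level takes one time unit.

#### S1.2.6 A fixed informed set

The set $B_0$ depends on the schedule. We now remove this dependence.

Start with $X_0=G_0\setminus C_0$. Repeatedly add to the current set $X$ a node $u\notin X$ with $T\mathbf 1_X(u)\ge1/8$, and call the final set $X^*$. It depends only on the faulty parties, and it is empty if $X_0$ is empty. Otherwise, suppose that $X$ reaches size $2|X_0|$. Its density is then at most $10\delta^2$, and at least half of its nodes satisfy $T\mathbf 1_X\ge1/8$. This contradicts Lemma 2(b). Hence $X^*$ has density at most $10\delta^2$.

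Let $Y_0=G_0\setminus B_0$ and $Y_{r+1}=\{u:T\mathbf 1_{Y_r}(u)\ge1/8\}$. Lemma 2(b) gives $|Y_{r+1}|\le|Y_r|/4$, so $Y_L$ is empty.

We claim that the good seats of every committee outside $X^*\cup Y_r$ obtain $z$ as their round-$r$ value. This holds for $r=0$. If $u\notin X^*\cup Y_{r+1}$, then $u+s_d\notin X^*\cup Y_r$ for more than three quarters of the indices $d$. More than two thirds of the seats in each of these committees are good. More than half of the pairs in Rule 6 therefore report $z$ and nothing else, which proves the claim. Each round takes one time unit.

Let $I$ consist of the honest parties with more than half of their agents at nodes outside $X^*$. All members of $I$ adopt $z$. Every party hosts at least $N/(2n)$ agents, so $I$ omits at most $40\delta^2n\le\delta n$ honest parties. $\square$

### S1.3 Proof of Theorem 3

Let $I$ be the set in Theorem 2, so that $|I|\ge2n/3$. Call a quorum or poll list *deficient* if less than $3/5$ of it lies in $I$. Let $Z$ consist of the values $y$ for which some $Q(y,i)$ is deficient. This set is fixed before the execution, and $|Z|<n$ by Lemma 4(a). We apply Theorem 2 with this $Z$.

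By Lemma 4(a), some honest party selects a deficient poll list with probability at most $n/R\le\eta/4$. In the balanced variant, we also require each honest $i$ to belong to the random recipient set of some member of $I\cap P(i,r_i)$. We may regard these sets as drawn in advance, independently of the labels. Given nondeficient lists, the requirement fails with probability at most $n\exp(-3\ell^2/(5n))\le\eta/4$.

All these conclusions hold together with probability at least $1-\eta$. Assume that they do. Write $z=(v,y)$ for the pair adopted by $I$, and let $\theta=\mathrm{poly}(\Lambda)$ be a time by which all members of $I$ have adopted it.

*Agreement and validity.* Members of $I$ answer only with $z$, and they form at least $3/5$ of every honest party's poll list. No honest party can decide on another pair.

*The number of requests.* Call $(i,r)$ *certified* if more than $m/10$ members of $I\cap Q(y,i)$ ever endorse it. Each member endorses at most one label for $i$, so there are at most $10n$ certified requests. Since $Q(y,i)$ is not deficient, every request admitted by an honest party that has adopted $z$ is certified. Let $U_0$ be the set of parties lying in more than $A$ poll lists of certified requests.

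*Termination.* Every honest $i$ obtains the candidate $y$ by time $\theta+1$. Every member of $I\cap P(i,r_i)$ admits its request by time $\theta+3$. Those outside $U_0$ answer at once.

In the balanced variant, Lemma 4(d) gives $|U_0|<\lceil\sqrt n\rceil\le\ell/10$. More than half of every honest poll list therefore answers with $z$, and all honest parties decide by time $\theta+4$.

In the light variant, counting gives $|U_0|\le10n\ell/A\le2^{-20}n$. Define

$$
U_{j+1}=\{i\text{ honest}:|P(i,r_i)\cap U_j|\ge\ell/10\}.
$$

Lemma 4(c) gives $|U_{j+1}|\le|U_j|/2$, so $U_L$ is empty. Suppose that all members of $I\setminus U_j$ have answered their honest requesters by time $\theta+3+j$, as holds for $j=0$. Every honest party outside $U_{j+1}$ then decides by time $\theta+4+j$. Those in $I$ answer all their admitted requests at that point. By induction, all honest parties decide by time $\theta+L+3$.

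*Communication.* Every message has $\mathrm{poly}(\Lambda)$ bits. By Lemma 4(b), each party sends at most $2m\ell$ endorsements. In the balanced variant, it also sends at most $\ell$ candidate messages, $m\ell$ requests, and $A$ answers. Together with Theorem 2, this proves (b).

In the light variant, each party sends at most $2m$ candidate messages. If an honest $i$ obtains a candidate $y'\ne y$, then more than half of $Q(y',i)$ lies outside $I$, so this quorum is deficient. By Lemma 4(a), honest parties have at most $2n$ candidates in total, and they send at most $2nm$ requests. Parties that adopt $z$ send at most $10n\ell$ answers in total. An honest party that adopts another pair never decides on it, and so sends at most $A$ answers. Since $\ell=m$, this proves (a). $\square$

### S1.4 Lemmas for Theorems 1–3

**Lemma 1 (Compression).** *For all sufficiently large $m$, there is a map $\Phi$ from the subsets of $[m]$ of size at most $m/2$ onto a set $\mathcal Y$ with $\ln|\mathcal Y|\le m^{0.95}$ and the following property. Let $H\subseteq[m]$ have size at least $2m/3$, and let $H'$ contain each element of $H$ independently with probability $1/4$. For every $y\in\mathcal Y$,*

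$$
\Pr\bigl(\text{some }W\supseteq H'\text{ has }|W|\le m/2\text{ and }\Phi(W)=y\bigr)\le\exp(-m^{0.4}).
$$

*Proof.* Let $w=\lfloor\frac14\log_2m\rfloor$ and $M=\lceil m(5/3)^w\rceil$. Draw $2m$ lists, each consisting of $M$ independent uniform tuples in $[m]^w$. A set *contains* a tuple if it contains all its entries. With positive probability, both of the following hold.

1. Every set of size at least $3m/5$ contains a tuple from every list. The failure probability is at most $2m\cdot2^me^{-m}$.
2. Every set of size at most $m/2$ contains at most $2M2^{-w}$ tuples from some list. By Markov's inequality and independence of the lists, the failure probability is at most $2^m2^{-2m}$.

Fix such lists. Define $\Phi(W)=(e,J)$, where $e$ indexes the first list satisfying property 2 for $W$, and $J$ is the set of all entries of the tuples of that list contained in $W$. Since $\frac14\log_2(6/5)>0.065$,

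$$
|J|\le4wm(5/6)^w\le m^{0.94}.
$$

The image of $\Phi$ thus has size at most $2m(m+1)^{m^{0.94}}\le\exp(m^{0.95})$.

Fix $y=(e,J)$. By property 1, we can greedily choose tuples from list $e$ with pairwise disjoint sets of entries inside $H\setminus J$, until fewer than $3m/5$ elements remain. This gives at least $(m/15-m^{0.94})/w\ge m/(20w)$ tuples.

If $W\supseteq H'$ and $\Phi(W)=y$, then $H'$ contains none of these tuples, because otherwise their entries would lie in $J$. The tuples are contained in $H'$ independently, each with probability at least $4^{-w}\ge m^{-1/2}$. The required probability is at most $\exp(-\sqrt m/(20w))\le\exp(-m^{0.4})$. $\square$

**Lemma 2 (Expansion at all levels).** *There are $D=\mathrm{poly}(L/\delta)$ vectors in $\mathbb F_2^L$, including zero and the unit vectors, such that the following hold on every $G_j$.*

*(a) For each $g:G_j\to[0,1]$, the nodes with $|Tg-\mathbb Eg|\ge\delta$ have density at most $\delta^2$.*

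*(b) For each $X$ of density at most $1/16$, at most $|X|/4$ nodes satisfy $T\mathbf 1_X\ge1/8$.*

*Proof.* We use a random Cayley graph (Alon and Roichman, 1994). Draw $\lceil16(L+1)/\delta^4\rceil$ uniform vectors. By Hoeffding's inequality and a union bound, with positive probability every nontrivial character has average at most $\delta^2/2$ in absolute value on them. After we add the $L+1$ prescribed vectors, these averages are at most $\delta^2$ in absolute value.

A nontrivial character of $G_j$ lifts to a nontrivial character of $G_0$. Therefore $\|Tg-\mathbb Eg\|_2\le\delta^2\|g-\mathbb Eg\|_2$ at every level. Chebyshev's inequality gives (a). It also bounds the number of nodes in (b) by $256\delta^4|X|\le|X|/4$. $\square$

**Lemma 3 (Selection table).** *There is a map $\sigma:\mathcal Y\to\{0,1\}^k$ such that, for every $X\subseteq\{0,1\}\times[k]$, fewer than $2k$ values $y$ satisfy*

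$$
\frac1k\bigl|\{i:(\sigma_i(y),i)\in X\}\bigr|<\frac{|X|}{2k}-\delta .
$$

*Proof.* Choose all bits $\sigma_i(y)$ independently and uniformly. For fixed $X$ and $y$, Hoeffding's inequality bounds the probability of the displayed event by $e^{-2\delta^2k}$. By (1), $|\mathcal Y|\le e^{\delta^2k}$. The probability that some $X$ has $2k$ such values is at most $4^k(e^{-\delta^2k})^{2k}<1$. $\square$

**Lemma 4 (Quorums and poll lists).** *With the parameters of Section 3.4, the sets $Q(y,i)$ and $P(i,r)$ can be chosen so that the following hold, where sets are counted by their indices.*

*(a) For every $I$ of size at least $2n/3$, fewer than $n$ quorums and fewer than $n$ poll lists have less than $3/5$ of their members in $I$.*

*(b) For every $y$, each party belongs to at most $2m$ of the quorums $Q(y,1),\dots,Q(y,n)$.*

*(c) For every $U$ of size at most $2^{-20}n$, at most $|U|/2$ poll lists have at least $\ell/10$ members in $U$.*

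*(d) In the balanced variant, for any family of at most $10n$ poll lists, fewer than $\lceil\sqrt n\rceil$ parties belong to more than $A$ lists of the family.*

*Proof.* Choose all the sets independently and uniformly among subsets of the required sizes. The Hoeffding and Chernoff bounds below remain valid for sampling without replacement. By (1), both $\ln(n|\mathcal Y|)$ and $\ln(nR)$ are at most $2m^{0.95}$.

For fixed $I$, any one set is deficient with probability at most $e^{-2m/225}$. Thus (a) fails with probability at most

$$
2^n\bigl(n|\mathcal Y|e^{-2m/225}\bigr)^n+2^n\bigl(nRe^{-2m/225}\bigr)^n .
$$

For fixed $y$, the number of quorums containing a given party is binomial with mean $m$. Thus (b) fails with probability at most $n|\mathcal Y|e^{-m/3}$.

For fixed $U$ as in (c), a poll list has at least $\ell/10$ members in $U$ with probability at most $2^\ell(2^{-20})^{\ell/10}=2^{-\ell}$. Thus (c) fails with probability at most $\sum_{s\ge1}n^s(nR2^{-\ell})^{s/2}$.

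For (d), fix $s=\lceil\sqrt n\rceil$ parties and $10n$ poll lists. The number of incidences between them has mean $10\ell s$. It exceeds $As$ with probability at most $2^{-As}\le2^{-2^{24}mn}$. There are at most $n^s(nR)^{10n}$ choices of parties and lists.

When the absolute constant in the definition of $k$ is large enough, the four failure probabilities sum to less than one. $\square$
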